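\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Qo}{\mathcal Q_\alpha}
\newcommand{\QD}{\mathcal Q^D_\alpha}
\newcommand{\QL}{\mathcal Q^L_\alpha}
\newcommand{\Qw}{\mathcal Q^w_\alpha}
\newcommand{\Mw}{\mathcal M^w_\alpha}
\newcommand{\DD}{\mathfrak D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\AAA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
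\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Cl}{\mathrm{Cl}}

\title{All small resolutions of Drinfeld's compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $\cB$ be the flag variety of a simply connected semisimple group $G$,
and let $\alpha=\sum a_i\,i$ be a nonnegative integral combination of simple
coroots. The space of maps $\PP^1\to\cB$ of degree $\alpha$ is compactified
by Drinfeld's space of quasimaps $\QD$, which is usually singular. For
$G=SL_n$ Kuznetsov \cite{Kuz} proved that Laumon's space of quasiflags $\QL$
\cite{Lau} is a small resolution of $\QD$, and he proposed to study small
resolutions for other groups. Since then the stalks of the $IC$ sheaf have
been computed for every $G$ by other means \cite{FFKM,BFGM}, and $\QD$ has
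been shown to be normal \cite{BF}. Stable maps give a resolution by an
orbifold for every $G$ (see \cite{FFKM,Cam}), but it contracts divisors. It
has been remarked that Laumon's space has no analogue for general $G$ (see
the introductions of \cite{BG2,BF}). However, we know of no theorem which
either excludes or constructs a small resolution outside type $A$.

In this paper we find all small resolutions of $\QD$, for every $G$ and every
$\alpha$. It turns out that $\QD$ has a small resolution unless
\begin{itemize}
\item $\alpha\ge 2i+j$, where $i,j$ are joined by a multiple edge and $i$ is
the shorter coroot, or
\item $\alpha\ge2(i_1+i_2+i_3+i_4)$, where $i_1,\dots,i_4$ form a diagram of
type $D_4$,
\end{itemize}
and in these two cases it has none. So small resolutions exist in all degrees
only in type $A$. On the other hand, for $E_8$ it suffices that one of the
four central coefficients of $\alpha$ equals $1$. The small resolutions are
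moduli spaces indexed by certain orders on the Dynkin diagram. For instance,
if $G=SL_n$ and all $a_i\ge2$, there are exactly $2^{n-2}$ of them, and $\QL$
is one. Resolutions are understood to be algebraic varieties, and we do not
assume that they are projective. In fact we only assume that they contract no
divisor; projectivity and smallness are among the conclusions.

Our spaces are towers of the parabolic compactifications $\widetilde\Bun_P$ of
Drinfeld and Braverman--Gaitsgory. A single step of such a tower is the stack
$\widetilde\Bun_{B,P}$ of \cite[\S\S6--7]{BG2}, where a stratified smallness
theorem is proved for it. One may also view them as spaces of quasimaps to GIT
quotients, as in \cite{CKM}. The plan of listing the small $\QQ$-factorial
models and selecting the smooth ones was used for minuscule Schubert varieties
by Perrin \cite{Per}, who extended Zelevinsky's resolutions \cite{Zel}.

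\section{The compactifications}

\subsection{Notations}
The ground field is $\CC$, and $C=\PP^1$ has coordinate $z$. We fix a Borel
subgroup $B\subset G$, a maximal torus $H\subset B$, and the unipotent radical
$N_-$ of the opposite Borel subgroup. The set $I$ of simple coroots, of
cardinality $l$, is the set of vertices of the Dynkin diagram. The fundamental
weights are $\omega_i$, and $V_\lambda$ is the irreducible $G$-module with
highest vector $v_\lambda$. For $J\subset I$ the standard Levi subgroup is
$M_J$; its derived group is simply connected.

We fix an invariant scalar product $(\ ,\ )$ on the coroot lattice. The words
\emph{long} and \emph{short} always refer to coroots. For
$\gamma=\sum c_i\,i\in\NN[I]$ put $|\gamma|=\sum c_i$ and
$\supp\gamma=\{i\mid c_i\ne0\}$. If $S\subset I$ is connected, then
$\gamma_S=\sum_{i\in S}i$ is a coroot. A \emph{string} is a subdiagram of type
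$A_p$, $p\ge1$, with its vertices $i_1,\dots,i_p$ listed from one end to the
other.

A \emph{modification} of a normal variety $\Omega$ will mean a normal variety
with a proper birational morphism to $\Omega$ which contracts no divisor. We
identify its Weil divisors with those of $\Omega$. A proper birational morphism
is \emph{small} if for each $e>0$ the points with fibers of dimension $\ge e$
form a set of codimension $>2e$. Such a morphism contracts no divisor. We will
often use van der Waerden's purity theorem.

\begin{thm}[{see \cite[1.40]{Deb}}]\label{purity}
Let $g:\cX'\to\cX$ be a birational morphism of normal varieties, with $\cX$
being $\QQ$-factorial. If $g$ contracts no divisor, then it is an open
embedding.
\end{thm}

\subsection{Drinfeld's compactification}
A quasimap of degree $\alpha$ is a system of invertible subsheaves
$\cL_\lambda\subset V_\lambda\otimes\cO_C$ of degrees
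$-\langle\lambda,\alpha\rangle$ satisfying the Pl\"ucker relations. With the
reduced structure, the quasimaps form an irreducible normal projective variety
$\QD$ of dimension $d=2|\alpha|+\dim\cB$ \cite[Theorem 1.2]{BF}. The genuine
maps form a smooth open subset $\Qo$.

A quasimap is determined by its defect $\sum_{t=1}^m\gamma_tx_t$, where the
points $x_t$ are distinct and $0\ne\gamma_t\in\NN[I]$, and by its saturation,
which is a genuine map of degree $\alpha-\gamma$, $\gamma=\sum\gamma_t$.
Fixing $\gamma_1,\dots,\gamma_m$ we get a stratum of codimension $2|\gamma|-m$.
The stratum with $m=1$ will be denoted by
$\DD_\gamma\cong\mathcal Q_{\alpha-\gamma}\times C$. For $i\in I$ the closure
$\partial_i$ of $\DD_i$ is a prime divisor (empty if $a_i=0$). It consists of
all quasimaps whose defect involves $i$.

Let $K_c(\gamma)$ be the number of ways to write $\gamma$ as an unordered sum
of $c$ positive coroots.

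\begin{thm}[{\cite[\S3]{FFKM}, \cite[Theorem 1.12]{BFGM}}]\label{IC}
The stalk of the $IC$ sheaf of $\QD$ at $\vphi\in\DD_\gamma$ has dimension
$K_c(\gamma)$ in degree $-d+2|\gamma|-2c$. Consequently, if $f$ is a small
resolution of a neighborhood of $\vphi$, then
$$\dim \mathrm H^{2|\gamma|-2c}(f^{-1}(\vphi),\QQ)=K_c(\gamma).$$
\end{thm}

\subsection{Zastava}\label{zastava}
The quasimaps which have no defect at $\infty$ and send $\infty$ to the base
point of $G/B$ form the affine variety $Z^\alpha$. The set
$\cU=N_-\cdot Z^\alpha\cong N_-\times Z^\alpha$ is open in $\QD$ and meets all
the strata. Its translates under $G\times PGL_2$ cover $\QD$. The zeros of the
projections $\cL_{\omega_i}\to\cO_C\,v_{\omega_i}$ define a map
$\eta:Z^\alpha\to\AAA^\alpha=\prod_i(\AAA^1)^{(a_i)}$. We need the following
properties of it; see \cite[\S\S6--7]{FM}, \cite[\S2]{BFGM} and
\cite[2.4]{FFKM}.

\begin{itemize}
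\item[(Z1)] (Factorization.) Over the set of pairs of disjoint divisors in
$\AAA^\beta\times\AAA^{\alpha-\beta}$, the pullback of $Z^\alpha$ is isomorphic
to $Z^\beta\times Z^{\alpha-\beta}$. The isomorphism is given by gluing: away
from the divisor of one factor, the glued family (that is, the $G$-bundle with
its subsheaves $\cL_\lambda$) is isomorphic to the other factor.
\item[(Z2)] For $i\in I$ the space $Z^i\cong\AAA^2$ consists of the quasimaps
$(z-a:u)$ to the Schubert line of $i$, and $\partial_i$ is given by $u=0$.
\item[(Z3)] The fiber $\eta^{-1}(\gamma\cdot0)\subset Z^\gamma$ has dimension
$|\gamma|$, and it has $\sum_cK_c(\gamma)$ irreducible components of this
dimension.
\end{itemize}

\subsection{The compactification attached to an order}
An \emph{order} is a listing $w=(r_1,\dots,r_l)$ of $I$. Put
$I_k=I\setminus\{r_1,\dots,r_k\}$ and $M_k=M_{I_k}$, so that $M_0=G$ and
$M_l=H$. Let $P_k\subset M_{k-1}$ be the standard parabolic subgroup with Levi
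factor $M_k$, and let $U_k$ be its unipotent radical. The normal affine variety
$$A_k=\Spec\CC[M_{k-1}/U_k]$$
carries an action of $M_{k-1}\times M_k$. It contains $M_{k-1}/U_k$ as an open
subset with complement of codimension at least two.

A \emph{generalized reduction of level $k$} consists of an $M_{k-1}$-bundle
$\cF_{k-1}$ and an $M_k$-bundle $\cF_k$ on $C$, and a section $\kappa_k$ of the
associated bundle with fiber $A_k$ which generically lies in $M_{k-1}/U_k$. It
is \emph{degenerate} at the points where it leaves $M_{k-1}/U_k$. Equivalently,
$\kappa_k$ is a system of injections of sheaves
$(W^{U_k})_{\cF_k}\to W_{\cF_{k-1}}$, one for each $M_{k-1}$-module $W$,
satisfying the Pl\"ucker relations. These data form the stack
$\widetilde\Bun_{P_k}$. When the degree of $\cF_k$ is fixed, it is
representable and proper over $\Bun_{M_{k-1}}$ \cite[\S1]{BG2}.

\begin{defn}
The space $\Mw$ classifies the chains
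$(\cF_0,\kappa_1,\cF_1,\dots,\kappa_l,\cF_l)$ of generalized reductions in
which $\cF_0$ is the trivial $G$-bundle and the line bundles
$\cL_\lambda=\lambda_{\cF_l}$ have degrees $-\langle\lambda,\alpha\rangle$.
The nowhere degenerate chains form an open subset isomorphic to $\Qo$. The
normalization of its closure is denoted by $\Qw$.
\end{defn}

If $\lambda$ is a character of $M_k$, then $\lambda_{\cF_k}=\cL_\lambda$. So
the degrees of all $\cF_k$ are fixed, and $\Mw$ is proper. Composing the
injections we get a quasimap, and thus a birational morphism
$$\pi_w:\Qw\to\QD.$$

\begin{remark}\label{typeA}
Let $U\subset SL_{p+1}$ be the unipotent radical of the maximal parabolic
subgroup attached to an end of the diagram. Then $SL_{p+1}/U$ is the set of
injective maps in $\Hom(\CC^p,\CC^{p+1})$, and its affine closure is this
vector space. In particular, for $G=SL_n$ and $w=(i_{n-1},\dots,i_1)$ we get
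$\Mw=\QL$.
\end{remark}

\subsection{Admissible orders}
For $0\ne\gamma\in\NN[I]$ let $r_w(\gamma)$ be the first vertex of
$\supp\gamma$ in the order $w$. Two orders $w,w'$ are \emph{equivalent} if
$r_w(\gamma_S)=r_{w'}(\gamma_S)$ for all connected $S\subset\supp\alpha$.

\begin{defn}
Let $i_1,\dots,i_p$ be a string. An \emph{obstruction with head $i_1$} is an
element $\beta$ of one of the following types, where $j,j'$ are neighbors of
$i_p$ outside the string:
\begin{itemize}
\item[(B)] $\beta=i_1+\dots+i_p+j$, with $j$ shorter than $i_p$;
\item[(C)] $\beta=2(i_1+\dots+i_p)+j$, with $j$ longer than $i_p$;
\item[(D)] $\beta=2(i_1+\dots+i_p)+j+j'$, with $j\ne j'$ of the same length
as $i_p$.
\end{itemize}
An order $w$ is \emph{admissible} if there is no obstruction $\beta\le\alpha$
with head $r_w(\beta)$.
\end{defn}

Admissibility depends only on the equivalence class of $w$.

\begin{main}
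Let $G$ and $\alpha$ be arbitrary.
\begin{itemize}
\item[a)] For every order $w$ the variety $\Qw$ is projective and
$\QQ$-factorial, and $\pi_w$ is small. Two of these varieties are isomorphic
over $\QD$ if and only if the orders are equivalent.
\item[b)] The variety $\Qw$ is smooth if and only if $w$ is admissible. In
this case $\Qw=\Mw$.
\item[c)] Every resolution of $\QD$ which contracts no divisor, in particular
every small resolution, is isomorphic to $\pi_w$ for an admissible $w$.
\item[d)] Such a resolution fails to exist exactly when $\alpha\ge2i+j$ for a
multiple edge $\{i,j\}$ with $i$ short, or $\alpha\ge2\gamma_S$ for a
subdiagram $S$ of type $D_4$.
\end{itemize}
\end{main}

\section{The fibers of $\pi_w$}

\subsection{The decomposition of a fiber}
Put $O=\CC[[z]]$ and $K=\CC((z))$. In the affine Grassmannian
$\Gr_k=M_k(K)/M_k(O)$ let $\Gr_k^\mu$ be the $M_k(O)$-orbit of $z^\mu$. We
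index these orbits by \emph{antidominant} $\mu$, that is, $(\mu,j)\le0$ for
$j\in I_k$. Let $S_k^\nu$ be the orbit of $z^\nu$ under the $K$-points of the
unipotent radical of $B\cap M_k$. Let $\check V_k(\mu)$ be the irreducible
module with lowest weight $\mu$ over the Langlands dual group of $M_k$.

\begin{thm}[{\cite[Theorem 3.2, Corollary 7.4]{MV}}]\label{MV}
The intersection $\Gr_k^\mu\cap S_k^\nu$ has pure dimension $|\nu-\mu|$ if it
is nonempty. The number of its irreducible components is the multiplicity of
$\nu$ in $\check V_k(\mu)$.
\end{thm}

Define
$$\Lambda_k=\{\mu\in\NN[I_{k-1}]\mid(\mu,j)\le0\text{ for all }j\in I_k\}.$$
If $0\ne\mu\in\Lambda_k$, then $\supp\mu$ is connected and contains $r_k$.
Indeed, the part $\mu'$ of $\mu$ on a connected component avoiding $r_k$ would
satisfy $(\mu',\mu')=(\mu',\mu)\le0$.

\begin{pro}\label{pieces}
Let $\vphi\in\QD$ have defect $\sum_x\gamma_xx$. To a point of $\Mw$ over
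$\vphi$ one can attach elements $\mu_k(x)\in\Lambda_k$ and weights $\nu_k(x)$
of $\check V_k(\mu_k(x))$ with the following properties.
\begin{itemize}
\item[a)] $\sum_k\nu_k(x)=\gamma_x$ for every $x\in C$.
\item[b)] In suitable trivializations over the formal disc at $x$ we have
$\kappa_k=z^{\mu_k(x)}$. Thus $\kappa_k$ is degenerate at $x$ if and only if
$\mu_k(x)\ne0$.
\item[c)] The points over $\vphi$ with given invariants are parametrized by an
iterated fibration with fibers $\Gr_k^{\mu_k(x)}\cap S_k^{\nu_k(x)}$. This
\emph{piece} of the fiber has dimension
$\sum_x\bigl(|\gamma_x|-\sum_k|\mu_k(x)|\bigr)$.
\end{itemize}
\end{pro}

\begin{proof}
We iterate the description of $\widetilde\Bun_P$ given in \cite[\S1]{BFGM}.
Suppose that the chain has been chosen up to $\cF_{k-1}$. The quasimap $\vphi$
gives a Borel reduction of $\cF_{k-1}$ at the generic point, and it extends
uniquely to $C$. It induces a $P_k$-reduction, and hence an $M_k$-bundle
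$\cF'_k$ with a Borel reduction. We trivialize the last reduction over each
formal disc.

To give $(\cF_k,\kappa_k)$ compatible with $\vphi$ is to give a bundle $\cF_k$
identified with $\cF_k'$ outside a finite set, that is, points $g_x\in\Gr_k$,
such that the resulting rational section $\kappa_k$ is regular. If
$g_x\in\Gr_k^\mu$, then $\kappa_k=z^\mu$ in suitable trivializations. This is
regular if and only if all weights of $W^{U_k}$ are nonnegative on $\mu$, for
every irreducible $M_{k-1}$-module $W$. Since $\mu$ is antidominant, the
smallest value is taken by the highest weight. So the condition is
$\mu\in\Lambda_k$.

Define the invariants by $g_x\in\Gr_k^{\mu_k(x)}\cap S_k^{\nu_k(x)}$. The
$H$-bundle of the extended Borel reduction of $\cF_k$ is that of $\cF_{k-1}$
twisted by $-\sum_x\nu_k(x)x$. So the whole chain lies over $\vphi$ exactly
when a) holds. The dimension is given by Theorem \ref{MV}.
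\end{proof}

Let $V=\bigoplus_iV_{\omega_i}$, and let $V_k\subset V$ be the $M_k$-submodule
generated by the highest vectors, so that $V_k=V_{k-1}^{U_k}$. A point of $\Mw$
gives subsheaves $E_k=(V_k)_{\cF_k}\subset V\otimes\cO_C$.

\begin{cor}\label{small}
The variety $\Qw$ is projective. Over a quasimap with total defect $\gamma$
supported at $m$ points, the fiber of $\pi_w$ has dimension at most
$|\gamma|-m$. In particular, $\pi_w$ is small, and $\Mw\setminus\Qo$ has
dimension less than $d$.
\end{cor}

\begin{proof}
For $n\gg0$ the subspaces $\mathrm H^0(E_k(n))$, $1\le k\le l$, define a map
from $\Mw$ to a product of Grassmannians. It is injective: $E_l$ determines
$\vphi$, and then $E_k$ determines the points $g_x\in\Gr_k$ because $V_k$ is a
faithful $M_k$-module. So the map is finite. The bound follows from
\ref{pieces}, since at each point of the defect some $\mu_k(x)$ is nonzero. It
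holds for $\Mw$, and hence for $\Qw$. The stratum has codimension
$2|\gamma|-m$, which gives the last assertions.
\end{proof}

\subsection{Smooth points}
We call $\mu\in\Lambda_k$ \emph{linear} if $\mu=0$ or $\supp\mu$ is a string
beginning with $r_k$. A point of $\Mw$ is \emph{linear} if all its invariants
$\mu_k(x)$ are.

\begin{pro}\label{smooth}
At a linear point $\Mw$ is smooth of dimension $d$, and $\Qw\to\Mw$ is an
isomorphism over a neighborhood of this point.
\end{pro}

We first look at the varieties $A_k$.

\begin{lem}\label{slice}
If $\mu\in\Lambda_k$ is linear, then $A_k$ is smooth at the point
$\lim_{z\to0}z^\mu U_k$.
\end{lem}

\begin{proof}
We may assume that $J=\supp\mu$ is nonempty. Let $R$ and $R_-$ be the unipotent
radicals of the standard and the opposite parabolic subgroups of $M_{k-1}$ with
Levi factor $M_J$. Let $f$ be the product of the highest matrix coefficients
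$\langle v_{\omega_j}^*,gv_{\omega_j}\rangle$ over $j\in I_{k-1}\setminus J$.
The set $\{f\ne0\}\subset M_{k-1}$ is the cell $R_-M_JR$. Since $M_k$
normalizes $U_k$, multiplication gives an isomorphism
$$R_-\times M_J/(U_k\cap M_J)\times(R\cap M_k)\ \cong\ \{f\ne0\}\subset
M_{k-1}/U_k.$$
Passing to rings of functions, we see that $\{f\ne0\}\subset A_k$ is the product
of an affine space and the affine closure of $M_J/(U_k\cap M_J)$. By Remark
\ref{typeA} the latter is the product of a torus and a vector space. Finally
$f(z^\mu)=1$, so our point lies in $\{f\ne0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
By \ref{pieces}b) and Lemma \ref{slice}, each $\kappa_k$ lands in the smooth
locus of $A_k$. Hence the deformations of $(\cF_{k-1},\kappa_k)$ over those of
$\cF_k$ are governed by the complex
$$\mathcal T_k=[\,(\operatorname{Lie}M_{k-1})_{\cF_{k-1}}\to
\kappa_k^*T_{A_k}\,]$$
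in degrees $-1,0$, with obstructions in $\mathbb H^1(C,\mathcal T_k)$. The
differential is generically surjective, so this group vanishes. Thus
$\widetilde\Bun_{P_k}\to\Bun_{M_k}$ is smooth at our point, of relative
dimension $\chi(\mathcal T_k)$. It follows that the stack of all chains is
smooth over $\Bun_H$ there. Since $\mathrm H^1(C,\cO_C)=0$, the map from the
point to $\Bun_G$ given by the trivial bundle is smooth. So $\Mw$ is smooth at
our point.

The boundary of $M_{k-1}/U_k$ has codimension at least two. Therefore on the
whole smooth locus of $A_k$ the equivariant line bundle $\det T_{A_k}$ is given
by a character of $M_k$. By Riemann--Roch, $\chi(\mathcal T_k)$ is the same as
at the points of $\Qo$, so the dimension is $d$. By \ref{small} our point lies
in the closure of $\Qo$, and the last assertion follows.
\end{proof}

\begin{lem}\label{linear}
If $w$ is admissible, then every $\mu\in\Lambda_k$ with $\mu\le\alpha$ is
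linear.
\end{lem}

\begin{proof}
Let $\mu\ne0$, $J=\supp\mu$ and $r=r_k$. The set $J$ is connected and $r$ is
its first vertex. No vertex of $J$ is shorter than $r$, for the path from $r$ to
the nearest such vertex would give an obstruction (B). So $r$ has minimal length
among the nonzero vectors of the lattice spanned by $J$.

Start from $i_1=r$ and move forward as long as the current vertex has exactly
one new neighbor in $J$ and is joined to it by a simple edge. We get a string
$i_1,\dots,i_p$. If $\mu$ is not linear, then $i_p$ has either a longer
neighbor in $J$ or two new neighbors of its own length. So there is an
obstruction $\beta$ of type (C) or (D) with head $r$ and support in $J$.

Suppose that some $i=i_t$ has coefficient $1$ in $\mu$. Let $\mu'\ne0$ be the
part of $\mu$ on $J\setminus\{i_1,\dots,i_t\}$. Then
$(\mu',i+\mu')=(\mu',\mu)\le0$, whence
$$(i+\mu',i+\mu')=(i,i)+2(\mu',i+\mu')-(\mu',\mu')<(i,i)=(r,r).$$
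This is impossible. Hence $\beta\le\mu\le\alpha$, which contradicts
admissibility.
\end{proof}

\subsection{The largest components of a fiber}

\begin{lem}\label{leading}
Let $\vphi\in\DD_\gamma$, let $r=r_k=r_w(\gamma)$, and let $c$ be the
coefficient of $r$ in $\gamma$. The piece over $\vphi$ with $\mu_k=cr$,
$\nu_k=\gamma$ and all other invariants zero consists of linear points, and all
other pieces have dimension less than $|\gamma|-c$. Hence
$\dim\pi_w^{-1}(\vphi)\le|\gamma|-c$, and the number of components of dimension
$|\gamma|-c$ is the multiplicity of $\gamma$ in $\check V_k(cr)$.
\end{lem}

\begin{proof}
For $k'<k$ we have $r_{k'}\notin\supp\gamma$, so $\mu_{k'}=\nu_{k'}=0$. The
elements $\nu_k-\mu_k$ and $\nu_{k'}$, $k'>k$, do not involve $r$. Hence
$\mu_k\ge cr$. Now apply \ref{pieces}, \ref{smooth}, \ref{MV} and the
finiteness of $\Qw\to\Mw$.
\end{proof}

The module $\check V_k(r_k)$ is the first graded piece of the nilradical of the
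parabolic subalgebra dual to $P_k$. Its weights have multiplicity one. They are
the coroots supported in $I_{k-1}$ in which $r_k$ has coefficient $1$.

Let $\gamma\le\alpha$ be a positive coroot in which $r_w(\gamma)$ has
coefficient $1$. We denote by $F^w_\gamma\subset\Qw$ the union, over all
$\vphi\in\DD_\gamma$, of the pieces singled out in Lemma \ref{leading}. It is
parametrized by a fiber bundle over $\DD_\gamma$ with irreducible fiber
$\Gr_k^{r_k}\cap S_k^\gamma$. So we obtain the following.

\begin{cor}\label{top}
The set $F_\gamma^w$ is irreducible of dimension $d-|\gamma|$, and its
complement in $\pi_w^{-1}(\DD_\gamma)$ has smaller dimension. If $\gamma$ is not
a coroot, or if $r_w(\gamma)$ has coefficient $\ge2$ in $\gamma$, then
$\dim\pi_w^{-1}(\DD_\gamma)<d-|\gamma|$.
\end{cor}

\begin{pro}\label{adjacent}
Let $w$ begin with $r$, and let $\gamma'\le\gamma$ be coroots in which $r$ has
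coefficient $1$, with $\gamma\le\alpha$. Then $F^w_\gamma$ lies in the closure
of $F^w_{\gamma'}$.
\end{pro}

\begin{proof}
If $\gamma\ne\gamma'$, choose $j\in\supp(\gamma-\gamma')$ with
$(\gamma-\gamma',j)>0$. Then $(\gamma,j)>0$ or $(\gamma',j)<0$, so $\gamma-j$ or
$\gamma'+j$ is a coroot. By induction we may assume that $\gamma=\gamma'+j$.

Put $M=M_1$ and $X_\nu=M(O)z^{-r}\cap S_1^\nu\subset\Gr_1$. Take a point of
$F_\gamma^w$, with defect at $x$. Its levels $k\ge2$ are nondegenerate, so they
give a Borel reduction of $\cF_1$. Trivialize it at $x$. Then the bundle
$\cF_1'$ from the proof of \ref{pieces} is the Hecke transform of $\cF_1$ at $x$
by a point $h\in X_{-\gamma}$. Indeed, the two trivializations differ by an
element of $(B\cap M)(K)$ which represents a point of
$\Gr_1^r\cap S_1^\gamma$, and $h$ is represented by its inverse.

\begin{lem}\label{crystal}
$X_{-\gamma}$ lies in the closure of $X_{-\gamma'}$.
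\end{lem}

So we can move $h$ along a curve whose general point lies in $X_{-\gamma'}$.
Keeping $\cF_1$ and its Borel reduction fixed, we get a deformation of $\cF_1'$.
The map $\Bun_{P_1}\to\Bun_M$ is smooth and the trivial $G$-bundle is rigid. So
after an \'etale base change the deformation lifts to a deformation of the
$P_1$-reduction of the trivial $G$-bundle. This gives a curve in $\Mw$ through
our point, whose general point has $\mu_1(x)=r$ and $\nu_1(x)=\gamma'$. It lies
in $\Qw$ by \ref{smooth}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{crystal}]
We use the reduction to rank one which defines the crystal of \cite{BG1}. Put
$\nu=-\gamma$. By Theorem \ref{MV} for the dual of $\check V_1(r)$, the varieties
$X_\nu$ and $X_{\nu+j}$ are irreducible, and $\dim X_{\nu+j}=\dim X_\nu+1$.

Let $L=M_{\{j\}}$. There is an $L(O)$-equivariant projection
$\rho:\bigcup_nS_1^{\nu+nj}\to\Gr_L$, under which each $S_1^{\nu'}$ is the
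preimage of the corresponding orbit $S_L^{\nu'}$. Over an $L(O)$-orbit $T$, the
set $M(O)z^{-r}\cap\rho^{-1}(T)$ is a homogeneous fiber bundle. The orbit $T$
is a space of jets $\PP^1(O/z^n)$, and the $S_L^{\nu'}$ cut it according to the
order of contact with a point. The $\nu'$ which occur form an unbroken sequence
with step $j$, invariant under the reflection in $j$, and each
$T\cap S_L^{\nu'}$ has codimension one in the closure of the next.

Let $T$ and $T'$ contain the images of the generic points of $X_\nu$ and
$X_{\nu+j}$. If $T$ meets $S_L^{\nu+j}$, the Lemma follows. Otherwise $\nu$ is
the last term of the sequence for $T$, so $(\nu,j)\ge0$. Then $T'\ne T$, and
$T'$ meets $S_L^\nu$. The part of $X_\nu$ over $T'$ has dimension
$\dim X_{\nu+j}-1=\dim X_\nu$. This contradicts the irreducibility of $X_\nu$.
\end{proof}

\section{The boundary divisors}

\subsection{Determinant bundles}
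Let $p:C\times\Qw\to\Qw$ be the projection, and let $n\gg0$. For $0\le k\le l$
consider the line bundle
$$\bigl(\det Rp_*E_k(n)\bigr)^{-1}\otimes
\bigotimes_\lambda\det Rp_*\cL_\lambda(n),$$
where $\lambda$ runs over the weights of $V_k$, with multiplicities. Over $\Qo$
a $B$-stable complete flag in $V_k$ gives a filtration of $E_k$ with quotients
$\cL_\lambda$, and so trivializes this line bundle. Let $\Theta_k$ be the
Cartier divisor of the resulting rational section. Put
$$q_k(\gamma)=\frac12\sum_\lambda\langle\lambda,\gamma\rangle^2,$$
summing over the same weights. This positive definite form depends only on
$I_k$, and $q_0$ is invariant under the Weyl group.

We will compute $\Theta_k$ on test curves. Let $\gamma\le\alpha$ be a positive
coroot, and let $\iota:SL_2\to G$ be the corresponding homomorphism. Let
$g(z,u)\in SL_2$ denote a matrix with first column $(z,u)$. The vectors
$\iota(g(z,u))v_\lambda$ are homogeneous polynomials in $z,u$. They define a
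family of points of $Z^\gamma$ over the divisor $\gamma\cdot0$, with parameter
$u$. By (Z1) we may glue it with a fixed genuine map in $Z^{\alpha-\gamma}$
whose divisor avoids $0$. The resulting curve in $Z^\alpha$ lies in $\Qo$ for
$u\ne0$ and in $\DD_\gamma$ for $u=0$. Let $\phi_\gamma:\AAA^1\to\Qw$ be its
lift.

\begin{lem}\label{test}
Let $r_w(\gamma)=r_s$. The only degenerate level of $\phi_\gamma(0)$ is $s$.
The order of $\phi_\gamma^*\Theta_k$ at $u=0$ equals $q_k(\gamma)$ for $k<s$, and
$0$ for $k\ge s$.
\end{lem}

\begin{proof}
Outside the point $z=u=0$ of $C\times\AAA^1$ the chain is induced from a
$B$-reduction. By Hartogs' theorem it has at most one extension to this point.
By (Z1) we may describe the extension using the family $\iota(g(z,u))$ on
$\AAA^2$. For $k<s$ we have $\iota(SL_2)\subset M_k$, so $\cF_k$ is trivial and
$\kappa_k$ is constant. For $k\ge s$ the Borel subgroup of $SL_2$ maps to $M_k$
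through the cocharacter $\gamma$. So $\cF_k$ is induced from a line bundle, and
$\kappa_k$ is nondegenerate for $k>s$. The section $\kappa_s$ extends because
$A_s$ is affine. This proves the first assertion. It also shows that for
$k\ge s$ the filtration of $E_k$ extends by subbundles, so the order is $0$.

Let $k<s$. The filtration extends to a filtration of $V_k\otimes\CC[z,u]$ by
saturated graded submodules. Each quotient has finite colength in the
corresponding $\cL_\lambda$, which is a free module with a generator of degree
$n_\lambda=\langle\lambda,\gamma\rangle$. Since $\det Rp_*$ is multiplicative in
exact sequences, the order of $\phi_\gamma^*\Theta_k$ is the sum of these
colengths. Comparing Hilbert series and using $\sum n_\lambda=0$, we find that
this sum is
$$\lim_{t\to1}\frac{\sum_\lambda(t^{n_\lambda}-1)}{(1-t)^2}
=\frac12\sum_\lambda n_\lambda^2=q_k(\gamma).\qedhere$$
\end{proof}

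\begin{pro}\label{theta}
We have $\Theta_k=\sum_{i\in I_k}q_k(i)\,\partial_i$. The divisor $\Theta_0$ is
the pullback of a Cartier divisor on $\QD$. Relative to $\pi_w$, each $\Theta_k$
is globally generated and $\Theta_1+\dots+\Theta_l$ is ample.
\end{pro}

\begin{proof}
The divisor $\Theta_k$ is a combination of the $\partial_i$. By (Z1) and (Z2)
the curve $\pi_w\phi_i$ crosses $\partial_i$ transversally at a smooth point of
$\QD$ lying on no other $\partial_j$. Over this point $\pi_w$ is finite, hence
an isomorphism. So the coefficients are given by Lemma \ref{test}. The bundle
$E_0$ is trivial and the $\cL_\lambda$ come from $C\times\QD$. Finally, the
$(\det Rp_*E_k(n))^{-1}$, $k\ge1$, are the pullbacks of the Pl\"ucker bundles
under the finite map from the proof of \ref{small}.
\end{proof}

For $k=0$ this recovers the Cartier boundary divisor of \cite[\S4]{BF}. The
formulas for $\Theta_0,\dots,\Theta_{l-1}$ are triangular, so all $\partial_i$
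are $\QQ$-Cartier on $\Qw$.

\begin{cor}\label{onelevel}
A point of $\Qw$ whose only degenerate level is $k$ lies on $\partial_{r_k}$ and
on no other $\partial_j$.
\end{cor}

\begin{proof}
The point lies over the boundary of $\QD$, hence on $\Theta_0$, hence on some
$\partial_{r_s}$. By \ref{pieces} the level $s$ is degenerate at the generic
point of $\partial_{r_s}$. This is a closed condition, so $s=k$.
\end{proof}

\subsection{The class group}

\begin{pro}\label{class}
The space $\Cl(\cU)\otimes\QQ$ is spanned by the $\partial_i$. Consequently
every $\Qw$ is $\QQ$-factorial.
\end{pro}

\begin{proof}
Let $e$ be the number of pairs of adjacent vertices in $\supp\alpha$. We first
show that $\Cl(\cU)=\Cl(Z^\alpha)$ has rank at most $e$. Let
$\Delta_{ij}\subset\AAA^\alpha$ be the prime divisor where a point of color $i$
meets another point of color $j$ (possibly $i=j$). By (Z1) and (Z2), the part of
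$Z^\alpha$ over the complement of these divisors is finitely covered by an open
subset of $\AAA^{2|\alpha|}$. So its class group is torsion.

By (Z1) and (Z3) all fibers of $\eta$ have dimension $|\alpha|$. Hence each
prime divisor in $\eta^{-1}(\Delta_{ij})$ dominates $\Delta_{ij}$, and the number
of such divisors is at most $\sum_cK_c(i+j)$. This sum is $2$ if $i,j$ are
adjacent, and $1$ otherwise. The equation of $\Delta_{ij}$ gives one relation
among these divisors. So the rank is at most $e$.

Now let $\sum n_i\partial_i$ be principal on $\cU$, and let $i,j\in\supp\alpha$
be adjacent. By \ref{leading} the fiber of $\pi_w$ over a point of
$\DD_{i+j}\cap\cU$ contains a complete curve $\Gamma$. Only $\partial_i$ and
$\partial_j$ can meet $\Gamma$. By \ref{theta} the vector
$(\partial_i\cdot\Gamma,\ \partial_j\cdot\Gamma)$ is nonzero and orthogonal to
$(q_0(i),q_0(j))$. It is also orthogonal to $(n_i,n_j)$. Thus $n_i/q_0(i)$ is
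constant on each connected component of $\supp\alpha$. As the diagram is a
forest, the $\partial_i$ span a space of dimension at least $e$.

The same holds for the translates of $\cU$, which gives the second assertion.
\end{proof}

\begin{cor}\label{chambers}
Every divisor on $\cU$ is semiample on $\pi_w^{-1}(\cU)$ for some order $w$.
\end{cor}

\begin{proof}
Write its class as $\sum_{i\in I}n_i\partial_i$ with $n_i\in\QQ$. Let $t_0$ be
the minimum of $n_i/q_0(i)$, and let $r_1$ be a vertex where it is attained.
Subtract $t_0q_0(i)$ from each $n_i$. The new coefficients are nonnegative and
vanish outside $I_1$. Repeat this with $I_1$ and $q_1$ to get $t_1$ and $r_2$,
and so on. For the resulting order the class equals $\sum_kt_k\Theta_k$, with
$t_k\ge0$ for $k\ge1$. Since $\cU$ is affine, it is semiample by \ref{theta}.
\end{proof}

\subsection{Singular points}

\begin{pro}\label{singular}
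If $w$ is not admissible, then $\pi_w^{-1}(\cU)$ is singular.
\end{pro}

\begin{proof}
Suppose that it is smooth. Let $\beta\le\alpha$ be an obstruction with head
$r=r_k=r_w(\beta)$.

(B) Here $\beta$ is a coroot shorter than $r$. By \ref{test} and \ref{onelevel}
the point $\phi_\beta(0)$ lies on $\partial_r$. This divisor is Cartier and
$\Theta_0\ge q_0(r)\partial_r$, so $\phi_\beta^*\Theta_0$ has order at least
$q_0(r)$. But by \ref{test} the order is $q_0(\beta)<q_0(r)$.

(C) Here $\beta$ is a coroot, so by \ref{IC} the fibers over $\DD_\beta\cap\cU$
have nonzero cohomology in degree $2|\beta|-2$. But by \ref{leading} their
dimension is at most $|\beta|-2$.

(D) Here $\supp\beta$ has type $D_{p+2}$ (with $D_3=A_3$). In the usual
coordinates $r=\varepsilon_1-\varepsilon_2$ and $\beta=2\varepsilon_1$. The
decompositions of $\beta$ into two positive coroots are
$(\varepsilon_1-\varepsilon_t)+(\varepsilon_1+\varepsilon_t)$, $2\le t\le p+2$.
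So by \ref{IC} a fiber over $\DD_\beta\cap\cU$ has
$\dim\mathrm H^{2|\beta|-4}=p+1$. By \ref{leading} the same number is the
multiplicity of $\beta$ in $\check V_k(2r)$. It may be computed for the Levi
subalgebra with diagram $\supp\beta\setminus\{r\}$, that is, for
$\mathfrak{so}_{2p+2}$. There it is the multiplicity of the zero weight in the
traceless part of $S^2\CC^{2p+2}$, which equals $p$.

In each case we have a contradiction.
\end{proof}

\section{Arbitrary resolutions}

In this section $\Omega$ is either $\QD$ or $\cU$. All spaces over $\QD$ are
restricted to $\Omega$ without change of notation. We fix a $\QQ$-factorial
modification $f:\cY\to\Omega$.

\subsection{The local structure}

\begin{pro}\label{local}
Every point of $\cY$ has a neighborhood on which, for some order $w$, the
birational map $\cY\dashrightarrow\Qw$ is an open embedding. In particular, the
fibers of $f$ satisfy the bound of Corollary \ref{small}, and $f$ is small.
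\end{pro}

\begin{proof}
After a translation we may assume that the point lies over $\cU$. Let
$\cY'\subset f^{-1}(\cU)$ be an affine neighborhood of it. The complement of
$\cY'$ in $f^{-1}(\cU)$ is a divisor $D$. By \ref{chambers}, $D$ is semiample on
$\cX=\pi_w^{-1}(\cU)$ for some $w$. So $\cX\setminus D$ is proper over an affine
variety, and hence over the spectrum of its own ring of functions. This spectrum
is $\cY'$, because $\cX\setminus D$ and $\cY'$ are normal and isomorphic in
codimension one. By \ref{purity} the proper map $\cX\setminus D\to\cY'$ is an
isomorphism.
\end{proof}

It remains to show that, for smooth $\cY$, one order works at all points. For
$r\in I$ put
$$\cY^{(r)}=\cY\setminus\bigcup_{j\ne r}\partial_j.$$
Choose an order $w(r)$ beginning with $r$, and put
$\cW_r=(\mathcal Q_\alpha^{w(r)})^{(r)}$.

\begin{lem}\label{W}
The birational map $\cY^{(r)}\dashrightarrow\cW_r$ is an open embedding.
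\end{lem}

\begin{proof}
By \ref{theta}, $\cW_r$ is the complement of the effective relatively ample
divisor $\Theta_1+\dots+\Theta_l$. So it is affine over $\Omega$. Our map is
regular in codimension one, and therefore regular. Now apply \ref{purity}.
\end{proof}

\subsection{The colors of top components}

\begin{defn}
A \emph{top component} of $\cY$ over $\DD_\gamma$ is an irreducible component of
$f^{-1}(\DD_\gamma)$ of dimension $d-|\gamma|$.
\end{defn}

By \ref{local} and \ref{top}, a top component has a dense subset in common with
some $F_\gamma^w$. So $\gamma$ is a coroot, and by \ref{onelevel} the generic
point of the component lies on exactly one divisor $\partial_r$. We call $r$ the
\emph{color} of the component. The coefficient of $r$ in $\gamma$ is $1$. For
$\cY=\Qw$ the color is $r_w(\gamma)$.

\begin{pro}\label{compare}
Suppose that for each $\gamma$ all top components of $\cY$ over $\DD_\gamma$ have
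color $r_w(\gamma)$. Then $\cY\cong\Qw$ over $\Omega$.
\end{pro}

\begin{proof}
Let $\Gamma$ be the normalization of the closure of the graph of
$\cY\dashrightarrow\Qw$ in $\cY\times_\Omega\Qw$. Suppose that $\Gamma\to\cY$
contracts a prime divisor $E$. The generic point of $E$ lies over a stratum with
total defect $\gamma$ supported at $m\ge1$ points. By \ref{small} and
\ref{local},
$$d-1=\dim E\le(d-2|\gamma|+m)+2(|\gamma|-m)=d-m.$$
So $m=1$, and the stratum is $\DD_\gamma$. Over it the fibers of both
projections of $\Gamma$ have dimension at most $|\gamma|-1$. Hence the images of
$E$ have dimension at least $d-|\gamma|$, and the generic point of $E$ goes to
the generic points of top components of $\cY$ and of $\Qw$.

Both components have color $r=r_w(\gamma)$. By Lemma \ref{W} the generic point of
$E$ lies over the open subset $\cY^{(r)}\times_\Omega(\Qw)^{(r)}$ of
$\cW_r\times_\Omega\cW_r$. There the closure of the graph is the diagonal, so
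$\Gamma\to\cY$ is a local isomorphism. This is a contradiction.

By \ref{purity} we get $\Gamma=\cY$. Thus $\cY\to\Qw$ is a proper morphism, and
by \ref{purity} and \ref{class} it is an isomorphism.
\end{proof}

\begin{thm}\label{global}
If $\cY$ is smooth, then $\cY\cong\Qw$ over $\Omega$ for some order $w$.
\end{thm}

\begin{proof}
By \ref{local}, $f$ is a small resolution. Let $\gamma\le\alpha$ be a positive
coroot. The fibers over $\DD_\gamma$ have dimension at most $|\gamma|-1$, and by
\ref{IC} each has exactly one component of this dimension. So there is exactly
one top component over $\DD_\gamma$. Denote its color by $r(\gamma)$.

We claim that for positive coroots $\gamma'\le\gamma$,
\begin{equation}\label{hered}
r(\gamma)\in\supp\gamma'\quad\Longrightarrow\quad r(\gamma')=r(\gamma).
\end{equation}
Put $r=r(\gamma)$; it has coefficient $1$ in $\gamma$ and in $\gamma'$. By
\ref{onelevel} the sets $F_\gamma^{w(r)}$ and $F_{\gamma'}^{w(r)}$ lie in
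$\cW_r$. By \ref{top} the open subset $\cY^{(r)}\subset\cW_r$ meets the first
set. By \ref{adjacent} it meets the second one too. So $\cY$ has a top component
of color $r$ over $\DD_{\gamma'}$, as claimed.

Now define $w$. First list the vertices outside $\supp\alpha$. At each later
step choose a connected component $S_k$ of $I_{k-1}$ and put
$r_k=r(\gamma_{S_k})$. Let $\gamma\le\alpha$ be a positive coroot with support
$S$, and let $r_w(\gamma)=r_k$. Then $r_k\in S\subset S_k$. Applying
\eqref{hered} to $\gamma_S\le\gamma$ and to $\gamma_S\le\gamma_{S_k}$, we get
$$r(\gamma)=r(\gamma_S)=r(\gamma_{S_k})=r_w(\gamma).$$
It remains to apply Proposition \ref{compare}.
\end{proof}

\begin{proof}[Proof of Main Theorem]
a) The first assertion is \ref{small} and \ref{class}. Equivalent orders give
isomorphic varieties by \ref{compare}. Conversely, for connected
$S\subset\supp\alpha$ the vertex $r_w(\gamma_S)$ is recovered from $\pi_w$ as the
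color of the top component over $\DD_{\gamma_S}$.

b) We always have $\mu_k(x)\le\nu_k(x)\le\alpha$. So for admissible $w$ all
points of $\Mw$ are linear by \ref{linear}, and \ref{smooth} applies. The
converse is \ref{singular}.

c) Combine \ref{global} with b).

d) We have to decide when an admissible order exists. Let $\alpha\ge2i+j$ as in
the statement. If $i$ precedes $j$ we meet an obstruction (C), and otherwise an
obstruction (B). Let $\alpha\ge2\gamma_S$ with $S$ of type $D_4$. The first
vertex of $S$ is the head of an obstruction (D) supported in $S$, with $p=1$ if
it is the center and $p=2$ if it is an end. So in both cases no order is
admissible.

Suppose that neither inequality holds. In each component of $\supp\alpha$ with a
multiple edge, mark the short end of this edge. In each component with a branch
vertex, mark a vertex of its subdiagram $D_4$ with coefficient $1$. The marked
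vertices have coefficient $1$ in $\alpha$ and are shortest in their components.
So they are not heads of obstructions $\beta\le\alpha$. The unmarked part of
$\supp\alpha$ is a disjoint union of strings. List the marked vertices first,
then each string from one end to the other, and then the rest of $I$. An
obstruction supported in a string has type (D) with $p=1$, and its head is the
middle vertex, which does not come first. So this order is admissible.
\end{proof}

\subsection{Applications}
An equivalence class of orders amounts to the following choices: pick a vertex in
each component of $\supp\alpha$, delete these vertices, and repeat. Thus the
classes correspond to the vertices of the product of the graph associahedra
\cite{CD} of the components of $\supp\alpha$. If $G$ is simply laced and all
$a_i\le1$, then every class is admissible.

\begin{cor}
Let $G=SL_n$ and let all $a_i$ be positive. An order is admissible if and only if
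no inner vertex $i$ with $a_i\ge2$ precedes both of its neighbors. The number of
small resolutions of $\QD$ is $2^{n-2}$ if $a_i\ge2$ at all inner vertices. It is
the Catalan number $\frac1n\binom{2n-2}{n-1}$ if $a_i=1$ at all inner vertices.
\end{cor}

\begin{proof}
The only obstructions are those of type (D) with $p=1$. In the first case we must
delete an end of the remaining string at every step. In the second case any vertex
may be deleted, which gives the Catalan recursion.
\end{proof}

The singular varieties $\Qw$ also have an intrinsic meaning.

\begin{cor}
The projective $\QQ$-factorial modifications of $\QD$ are exactly the varieties
$\Qw$.
\end{cor}

\begin{proof}
Let $\cY$ be such a modification. By \ref{chambers} an ample divisor of $\cY$ is
semiample on $\pi_w^{-1}(\cU)$ for some $w$. It defines a morphism
$\pi_w^{-1}(\cU)\to f^{-1}(\cU)$, which is an isomorphism by \ref{purity}. A top
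component of $\cY$ dominates its stratum, so it meets $f^{-1}(\cU)$. Hence
\ref{compare} applies.
\end{proof}

\begin{cor}
The resolutions of the zastava space $Z^\alpha$ which contract no divisor are the
varieties $\pi_w^{-1}(Z^\alpha)$, one for each class of admissible orders. In
particular, $Z^\alpha$ has a small resolution if and only if $\QD$ has one.
\end{cor}

\begin{proof}
The map $\pi_w$ is $G$-equivariant, so
$\pi_w^{-1}(\cU)=N_-\times\pi_w^{-1}(Z^\alpha)$. Multiply a given resolution by
$N_-$, and apply \ref{global} with $\Omega=\cU$ and \ref{singular}. The class of
$w$ is determined by the colors of the top components, as before.
\end{proof}

\end{document}
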